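\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\head}[1]{\bigskip\noindent\underline{\textbf{#1}}\smallskip\par\noindent}
\allowdisplaybreaks

\begin{document}

\title{\bf The heat flow of area-preserving maps\\ between closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
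\noindent We study the $L^2$-gradient flow of the Dirichlet energy among area-preserving maps between two closed Riemannian surfaces. We construct a global solution, with no smallness or curvature assumption, which is a homeomorphism at every time and satisfies the equation almost everywhere. It subconverges to a critical point, and it converges exponentially on round spheres and flat tori. On flat tori it is smooth after a finite time.
\end{abstract}

{\small\textbf{Keywords:} area-preserving maps, incompressible elasticity, minimizing movements, Lagrangian mean curvature flow}

\section{Introduction}

Let $M$ and $N$ be smooth, closed, connected, oriented Riemannian surfaces of the same genus and area, with area forms $\omega_M$ and $\omega_N$. We regard both as isometrically embedded in Euclidean spaces, and we set
\[
\D:=\{u:M\to N \text{ smooth diffeomorphism}\,|\, u^*\omega_N=\omega_M\},\qquad
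E(u):=\frac12\int_M|du|^2\,dx .
\]
The $L^2$-gradient flow of $E$ on $\D$ is the system
\begin{equation}\label{flow}
\pd_t u=\tr\nabla du-(\nabla p)\circ u,\qquad \det du=1 .
\end{equation}
Here $\tr\nabla du$ is the tension field, and the pressure $p(\cdot,t):N\to\R$ is the Lagrange multiplier of the constraint. Thus \eqref{flow} is the incompressible version of the harmonic map heat flow. It also describes the overdamped motion of an incompressible neo-Hookean solid. Indeed, on a flat torus the velocity $v=\pd_tu\circ u^{-1}$ and the deformation gradient $F=\nabla u\circ u^{-1}$ solve
\begin{equation}\label{euler}
v+\nabla p=\dv(FF^T),\qquad \dv v=0,\qquad \pd_tF+v\cdot\nabla F=\nabla v\,F .
\end{equation}
The energy bounds the stress $FF^T$ only in $L^1$, and it gives no control on $\nabla v$. This is the main obstacle to the construction of solutions with large data.

We denote by $\A$ the closure of $\D$ in $H^1$. Our first result is the following.

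\begin{thm}\label{thm:ex}
For every $u_0\in\A$ there exists a continuous map $u:M\times[0,\infty)\to N$, with $u(0)=u_0$, $u\in L^\infty(0,\infty;H^1)$ and $\pd_tu\in L^2(M\times(0,\infty))$, which has the following properties.

(i) For all $t$, the map $u(t)$ is an area-preserving homeomorphism. For a.e.\ $t$ it belongs to $\A$, and every smooth divergence-free vector field $\xi$ on $N$ satisfies
\begin{equation}\label{weak}
\int_M \pd_tu\cdot\xi(u)+\nabla u:\nabla(\xi\circ u)\,dx=0 .
\end{equation}

(ii) For a.e.\ $t$ we have $u(t)\in W^{2,r}$ for all $r<2$, and \eqref{flow} holds a.e.\ in $M$ with a pressure $p(t)\in W^{1,r}(N)$. Moreover
\begin{equation}\label{second}
\int_t^{t+1}\!\!\int_M\frac{|\nabla du|^2}{|du|^2}\,dx\,dt'\le C(M,N)\,E(u_0)\qquad\text{for all }t\ge0 .
\end{equation}

(iii) For $s=0$ and for a.e.\ $s>0$ we have
\[
E(u(t))+\int_s^t\!\!\int_M|\pd_tu|^2\,dx\,dt'\le E(u(s))\qquad\text{for all }t\ge s .
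\]

(iv) If \eqref{flow} has a smooth solution on $M\times[0,T]$ with initial datum $u_0$, then $u$ coincides with it on $[0,T]$.
\end{thm}

The next two theorems describe the solutions that we construct for large times.

\begin{thm}\label{thm:long}
There are times $t_n\to\infty$ such that $u(t_n)$ converges in $W^{1,r}$, for all $r<\infty$, to a homeomorphism $u_\infty\in\A$ which is homotopic to $u_0$ and solves
\[
\tr\nabla du_\infty=(\nabla p_\infty)\circ u_\infty .
\]
If $M$ and $N$ are round spheres, then $u_\infty$ is an isometry. If they are flat tori, then $u_\infty$ is affine. In these two cases $\|u(t)-u_\infty\|_{H^1}\le Ce^{-ct}$ for all $t\geq 0$, where $C,c>0$ depend on $M$, $N$ and $E(u_0)$.
\end{thm}

\begin{thm}\label{thm:reg}
Let $M$ and $N$ be flat tori. There is a constant $C$, depending on $M$, $N$ and the homotopy class of $u_0$, such that $u$ is smooth for $t>CE(u_0)$. Moreover $u(t)\to u_\infty$ exponentially fast in $C^m$ for every $m$.
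\end{thm}

We do not prove that the solution is smooth at all positive times, nor that it is unique beyond (iv). Notice however that it is always continuous. The unconstrained flow of Eells and Sampson \cite{ES} also has global weak solutions on surfaces \cite{St}, but it can develop discontinuities in finite time \cite{CDY}.

To our knowledge, the global existence of weak solutions of \eqref{flow} for large data was open, even on the flat torus. The closest result is due to Brenier \cite{Br}, who studied \eqref{euler} with a single divergence-free field in place of the two columns of $F$, that is, Moffatt's magnetic relaxation equation. In two dimensions he constructed \emph{dissipative} solutions, for which the first equation is replaced by a family of inequalities. For the same model, global smooth solutions are known near a constant field or after regularizing the velocity \cite{BFV}. When Darcy's law in \eqref{euler} is replaced by the Navier--Stokes equations, we refer to \cite{LLZ,HL} for solutions near equilibrium, to \cite{Ka} for dissipative solutions, and to the preprint \cite{HL2} for an approach to large data based on the effective viscous flux, which has no counterpart here. A flow of diffeomorphisms of flat tori which does not preserve area is studied in \cite{AC}.

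We construct the solution by minimizing movements \cite{AGS}. The constraint is imposed exactly at each step and the multiplier is recovered afterwards, as is done in \cite{NP} for finitely many constraints. The main new point is estimate \eqref{second}, which makes the stress compact. We prove it by deforming almost-minimizers with the Lagrangian mean curvature flow of their graphs, in the manner of the flow interchange technique of Matthes, McCann and Savar\'e \cite{MMS}. In constant curvature, Wang \cite{Wa} proved that this auxiliary flow exists for all time. For general metrics we use Behrndt's modified flow \cite{Be} and adapt Wang's proof (see \cite{Le} for a version in which the metrics move by Ricci flow). Theorem \ref{thm:reg} rests on a second observation: the pressure gradient can be written as a sum of commutators acting on $\nabla^2u$.

Section \ref{sec:pre} contains the first variation and the compactness results. In Section \ref{sec:ex} we set up the scheme and prove the three theorems. The auxiliary flow is constructed in the Appendix.

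\section{First variation and preliminary estimates}\label{sec:pre}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. Unless otherwise stated, constants depend only on $M$ and $N$. For $u\in\D$ the singular values of $du$ are $\lambda_1=\lambda\ge1$ and $\lambda_2=1/\lambda$. Hence $E(u^{-1})=E(u)\ge|M|$.

\begin{lem}\label{lem:equi}
The maps $u\in\A$ with $E(u)\le\Lambda$ are area-preserving homeomorphisms. These maps and their inverses have a common modulus of continuity, depending on $\Lambda$.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem it suffices to consider $u\in\D$. Let $x\in M$ and let $\delta$ be small. The Courant--Lebesgue lemma gives $r\in(\delta,\sqrt\delta)$ such that $u(\pd B_r(x))$ lies in a closed geodesic disc $D$ of radius $C(\Lambda/|\log\delta|)^{1/2}$. The connected set $N\setminus D$ is either contained in $u(B_r(x))$ or disjoint from it. The first case is impossible, because $|N\setminus D|>|B_r(x)|$. Thus $u(B_\delta(x))\subset D$. The same argument applies to $u^{-1}$.
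\end{proof}

In particular, if such maps $u_n$ converge to $u$ in $L^2$, then $u$ is an area-preserving homeomorphism and $u_n^{\pm1}\to u^{\pm1}$ uniformly. By density of continuous functions, composition with $u_n^{\pm1}$ then preserves strong and weak convergence in $L^r$, $1<r<\infty$. Since the inverse of a $2\times2$ matrix of determinant one is linear in its entries, it follows that every $u\in\A$ satisfies $u^{-1}\in H^1$ and $d(u^{-1})\circ u=(du)^{-1}$.

Let $\xi$ be a smooth divergence-free field on $N$ with flow $\phi_\ve$. If $u\in\A$, then $\phi_\ve\circ u\in\A$. Setting $\vp=u^{-1}$ and summing over the Euclidean components of $\vp$, we have
\begin{equation}\label{var}
\frac{d}{d\ve}\Big|_{\ve=0}E(\phi_\ve\circ u)=\int_M\nabla u:\nabla(\xi\circ u)\,dx=-\int_N(\nabla\vp\otimes\nabla\vp):\nabla\xi\,dy .
\end{equation}
The last equality holds because $du\,du^T+\nabla\vp\otimes\nabla\vp=|du|^2\,\mathrm{Id}$.

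We now turn to the graph $\Sigma\subset M\times N$ of a map $u\in\D$. We denote by $A$, $H$ and $d\mu$ its second fundamental form, mean curvature vector and area element. Functions on $\Sigma$, $M$ and $N$ are identified through the projections. Letting $w:=\lambda+1/\lambda$, we have
\begin{equation}\label{w}
w^2=2+|du|^2\le2|du|^2,\qquad d\mu=w\,dx,\qquad E(u)=\frac12\int_\Sigma w\,d\mu-|M| .
\end{equation}
Choose orthonormal bases with $du\,\alpha_i=\lambda_i\beta_i$, and let $\ell_i=(1+\lambda_i^2)^{1/2}$, so that $\ell_1\le w$ and $\ell_2\le\sqrt2$. The vectors $e_i=(\alpha_i,\lambda_i\beta_i)/\ell_i$ and $\nu_i=(-\lambda_i\alpha_i,\beta_i)/\ell_i$ form orthonormal tangent and normal frames of $\Sigma$. Therefore
\begin{gather}\label{grad}
|\nabla_Mf|\le w|\nabla_\Sigma f|,\qquad |\nabla_Nf|\le w|\nabla_\Sigma f|,\\ \label{hess}
u_{ij}^k:=\langle\nabla du(\alpha_i,\alpha_j),\beta_k\rangle=\ell_i\ell_j\ell_k\langle A(e_i,e_j),\nu_k\rangle .
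\end{gather}
We define
\[
\rho^2:=w^2|A|^2+|\nabla_\Sigma w|^2,\qquad J_0(u):=\int_M\rho^2\,dx ,
\]
and we let $J$ be the lower semicontinuous envelope of $J_0$ on $\A$, that is,
\[
J(u):=\inf\big\{\liminf_n J_0(u_n)\,|\,u_n\in\D,\ u_n\to u\text{ in }H^1\big\}.
\]

\begin{lem}\label{lem:comp}
The set $\K_\Lambda:=\{u\in\A\,|\,E(u)+J(u)\le\Lambda\}$ is bounded in $W^{2,r}$ for all $r<2$ and compact in $W^{1,r}$ for all $r<\infty$. Its elements satisfy
\begin{equation}\label{Jhess}
\int_M\frac{|\nabla du|^2}{|du|^2}\,dx\le CJ(u).
\end{equation}
\end{lem}

\begin{proof}
Let $u\in\D$. By \eqref{hess} we have $|u_{ij}^k|\le\sqrt2\,w^2|A|$ unless $i=j=k=1$. The remaining component is obtained by differentiating the first identity in \eqref{w}, which gives $w\,\pd_{\alpha_1}w=\lambda u_{11}^1+\lambda^{-1}u_{12}^2$. Using \eqref{grad} and $w\le2\lambda$, we get
\[
|\nabla du|\le Cw\rho,\qquad |\nabla_M\log w|\le\rho .
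\]
Thus a bound on $E+J_0$ controls $\log w$ in $H^1(M)$. By Trudinger's inequality it controls $w$ in every $L^r$ with $r<\infty$, and hence $u$ in $W^{2,r}$ for $r<2$. The assertions follow by approximation, Rellich's theorem and lower semicontinuity.
\end{proof}

The functional $J_0$ is, up to lower order terms, the rate at which $E$ decreases along the auxiliary flow. The following statement is proved in the Appendix.

\begin{prop}\label{prop:aux}
For every $u\in\D$ there is a smooth path $(U_s)_{s\ge0}$ in $\D$ with $U_0=u$ and
\begin{equation}\label{aux1}
\frac{d}{ds}E(U_s)\le-J_0(U_s)+CE(U_s),\qquad \|\pd_sU_s\|^2\le C\big(J_0(U_s)+E(U_s)\big).
\end{equation}
If $M$ and $N$ have constant curvature $K$, then
\begin{equation}\label{aux2}
\frac{d}{ds}E(U_s)=-J_0(U_s)-K\big(E(U_s)-|M|\big),\qquad \|\pd_sU_s\|^2\le\tfrac43J_0(U_s).
\end{equation}
\end{prop}

\section{Existence of solutions}\label{sec:ex}

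Throughout this section we fix $u_0\in\A$ and set $E_0:=E(u_0)$.

\subsection{The time discretization}

\head{The minimization step}
For $f\in\A$ and $\sigma>0$ we consider the functional
\[
\Phi(u):=E(u)+\frac{\mathsf d(u,f)^2}{2\sigma},\qquad \mathsf d(u,f)^2:=\int_M\dist_N(u,f)^2\,dx .
\]

\begin{prop}\label{prop:min}
The functional $\Phi$ has a minimizer $u$ in $\A$ such that
\begin{equation}\label{key}
J(u)\le C\big(E(u)+\sigma^{-2}\mathsf d(u,f)^2\big).
\end{equation}
If $M$ and $N$ have constant curvature $K\ge0$, it also satisfies
\begin{equation}\label{key2}
J(u)+2K\big(E(u)-|M|\big)\le\tfrac43\,\sigma^{-2}\mathsf d(u,f)^2 .
\end{equation}
\end{prop}

\begin{proof}
Since $\Phi$ is continuous in $H^1$, we have $m:=\inf_\A\Phi=\inf_\D\Phi$. For $n\ge2$ choose $U_0\in\D$ with $\Phi(U_0)\le m+n^{-2}$, and let $U_s$ be given by Proposition \ref{prop:aux}. Let $s_n$ be a minimum point of $\Phi(U_s)+s/n$ on $[0,1]$, and set $z_n:=U_{s_n}$. Comparison with $s=0$ gives $\Phi(z_n)\le m+n^{-2}$ and $s_n\le1/n<1$.

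The upper right derivative of $\mathsf d(U_s,f)$ is at most $\|\pd_sU_s\|$. Hence the minimality of $s_n$ yields
\[
-\frac1n\le\frac{d}{ds}E(U_s)+\frac{\mathsf d(z_n,f)}{\sigma}\|\pd_sU_s\|\qquad\text{at }s=s_n .
\]
By \eqref{aux1} and Young's inequality,
\[
J_0(z_n)\le C\big(E(z_n)+\sigma^{-2}\mathsf d(z_n,f)^2\big)+2/n .
\]
By Lemma \ref{lem:comp}, a subsequence of $z_n$ converges in $H^1$. Its limit minimizes $\Phi$ and satisfies \eqref{key}. To obtain \eqref{key2} we use \eqref{aux2} and the inequality $a(\frac43J_0)^{1/2}\le\frac12J_0+\frac23a^2$.
\end{proof}

\head{The discrete pressure}
Assume $E(f)\le E_0$. Comparison with $f$ gives $E(u)\le E_0$ and $\mathsf d(u,f)^2\le2\sigma E_0$. By Lemma \ref{lem:equi}, $\sup_M\dist_N(u,f)\to0$ as $\sigma\to0$, uniformly in $f$. From now on we take the time step so small that this distance is less than the injectivity radius of $N$. The discrete velocity $V:=-\sigma^{-1}\exp_u^{-1}f$ is then well defined, and
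\begin{equation}\label{vel}
\|V\|=\frac{\mathsf d(u,f)}\sigma,\qquad \Big|\frac{u-f}{\sigma}-V\Big|\le C\dist_N(u,f)\,|V| .
\end{equation}
The variations in \eqref{var} give
\begin{equation}\label{EL}
\int_M V\cdot\xi(u)+\nabla u:\nabla(\xi\circ u)\,dx=0\qquad\text{whenever }\dv\xi=0 .
\end{equation}
Thus the field $(\tr\nabla du-V)\circ u^{-1}$, which lies in $L^r(N)$ for all $r<2$, annihilates all smooth divergence-free fields. By the Hodge decomposition there is $p\in W^{1,r}(N)$, with zero mean, such that
\begin{equation}\label{ELp}
V=\tr\nabla du-(\nabla p)\circ u .
\end{equation}

\head{Interpolations and uniform bounds}
Fix a time step $\tau$. Given $u_{k-1}$, for each $\sigma\in(0,\tau]$ let $u_{k,\sigma}$ be a minimizer provided by Proposition \ref{prop:min} with $f=u_{k-1}$, and let $V_{k,\sigma}$ be its velocity. We set $u_k:=u_{k,\tau}$ and $V_k:=V_{k,\tau}$, and we call $p_k$ the corresponding pressure. For $t=(k-1)\tau+\sigma$ we define
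\begin{gather*}
\bar u_\tau(t):=u_k,\qquad \bar V_\tau(t):=V_k,\qquad \tilde u_\tau(t):=u_{k,\sigma},\qquad \tilde V_\tau(t):=V_{k,\sigma},\\
\hat u_\tau(t):=u_{k-1}+\frac\sigma\tau(u_k-u_{k-1}).
\end{gather*}
At $t=0$ the three interpolations are set equal to $u_0$.

We recall De Giorgi's argument for the energy inequality \cite[Chapter 3]{AGS}. Let $m(\sigma)\le E(u_{k-1})$ be the minimum value. Using each $u_{k,\sigma}$ as a competitor for the other values of $\sigma$, we see that $\mathsf d(u_{k,\sigma},u_{k-1})$ is nondecreasing, $m$ is nonincreasing, and $-m'(\sigma)\ge\frac12\|V_{k,\sigma}\|^2$ a.e. Integrating and summing, we obtain
\begin{equation}\label{den}
E(u_l)+\frac12\int_{k\tau}^{l\tau}\|\bar V_\tau\|^2+\|\tilde V_\tau\|^2\,dt\le E(u_k)\qquad\text{for }0\le k\le l .
\end{equation}
Together with \eqref{key}, this gives
\begin{equation}\label{dJ}
\int_t^{t+1}J(\bar u_\tau)\,dt'\le CE_0\qquad\text{for all }t\ge0 .
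\end{equation}

\subsection{Convergence of the approximations}

By \eqref{vel} and \eqref{den}, $\pd_t\hat u_\tau$ is bounded in $L^2(M\times(0,\infty))$, and $\pd_t\hat u_\tau-\bar V_\tau\to0$ in this space as $\tau\to0$. The three interpolations differ by $O(\sqrt\tau)$ in $L^2(M)$. By Lemma \ref{lem:equi} and the Arzel\`a--Ascoli theorem, along a sequence $\tau\to0$ we have
\begin{equation}\label{conv}
\begin{gathered}
\bar u_\tau(t),\ \tilde u_\tau(t)\to u(t)\quad\text{uniformly and weakly in $H^1$, for every }t,\\
\bar V_\tau\rightharpoonup\pd_tu\quad\text{in }L^2(M\times(0,\infty)).
\end{gathered}
\end{equation}
The maps $u(t)$ are equicontinuous area-preserving homeomorphisms, and they depend continuously on $t$ in $L^2$. Hence $u$ is continuous. For every $\chi\in C^\infty(N)$ the integral $\int_M\chi(u(t))\,dx$ is constant in time. Therefore the tangent field $v:=\pd_tu\circ u^{-1}$ is divergence-free for a.e.\ $t$.

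\begin{lem}\label{lem:strong}
For every $T>0$ we have $\bar u_\tau\to u$ in $L^2(0,T;H^1)$.
\end{lem}

\begin{proof}
By \eqref{dJ}, the set of $t\in(0,T)$ with $\bar u_\tau(t)\notin\K_\Lambda$ has measure at most $C(T,E_0)/\Lambda$. Since $\K_\Lambda$ is compact in $H^1$, for every $\ve>0$ we have
\[
\|f-g\|_{H^1}^2\le\ve+C(\ve,\Lambda)\|f-g\|^2\qquad\text{for all }f,g\in\K_\Lambda .
\]
Using the energy bound at the remaining times, we get
\[
\limsup_{\tau,\tau'\to0}\int_0^T\|\bar u_\tau-\bar u_{\tau'}\|_{H^1}^2\,dt\le\ve T+\frac{C(T,E_0)}\Lambda .
\]
It remains to let $\ve\to0$ and $\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
(i) Up to a further subsequence, $\bar u_\tau(t)\to u(t)$ in $H^1$ for a.e.\ $t$, so that $u(t)\in\A$. We multiply \eqref{EL} by a test function of time and pass to the limit using \eqref{conv} and Lemma \ref{lem:strong}. Letting $\xi$ vary in a countable $C^1$-dense set of divergence-free fields gives \eqref{weak}.

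(ii) By Fatou's lemma, \eqref{dJ} holds for $u$. Lemma \ref{lem:comp} then gives the regularity of $u(t)$ and \eqref{second}. The pressure is obtained as in \eqref{ELp}.

(iii) We claim that $\|\pd_tu(t)\|\le L(t):=\liminf_\tau\|\tilde V_\tau(t)\|$ for a.e.\ $t$. If $L(t)<\infty$, take a subsequence which attains it. By \eqref{key} the maps $\tilde u_\tau(t)$ then stay in some $\K_\Lambda$, so they converge to $u(t)$ in $H^1$. From \eqref{weak} and \eqref{EL} we infer
\[
(v(t),\xi)=\lim_\tau\int_M\tilde V_\tau(t)\cdot\xi(\tilde u_\tau(t))\,dx\le L(t)\|\xi\| .
\]
The claim follows, since $v(t)$ is an $L^2$ limit of smooth divergence-free fields. We can now pass to the limit in \eqref{den} by lower semicontinuity and Fatou's lemma, starting from any $s$ such that $\bar u_\tau(s)\to u(s)$ in $H^1$.

(iv) We follow the relative energy argument of \cite{Br}. Let $u_*$ be the smooth solution, $v_*$ its velocity field, $\vp_*=u_*^{-1}$, $\vp=u^{-1}$ and $\chi=\vp-\vp_*$. Set
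\[
B(f,g):=\frac12\int_N(\nabla f\otimes\nabla g+\nabla g\otimes\nabla f):\nabla v_*\,dy .
\]
By \eqref{weak} and \eqref{var} we have $B(\vp,\vp)=(v,v_*)$ and $B(\vp_*,\vp_*)=\|v_*\|^2$. We also have $(\xi\cdot\nabla\vp_*,\Delta\vp_*)=-(\xi,v_*)$ for every divergence-free $\xi\in L^2$. The function $(\vp,\Delta\vp_*)=\int_Mx\cdot\Delta\vp_*(u(x,t),t)\,dx$ is absolutely continuous. Since $\pd_t\vp_*=-v_*\cdot\nabla\vp_*$, its derivative is
\begin{align*}
\frac d{dt}(\vp,\Delta\vp_*)&=-(v\cdot\nabla\vp,\Delta\vp_*)+\big(\nabla\vp,\nabla(v_*\cdot\nabla\vp_*)\big)\\
&=-\big((v-v_*)\cdot\nabla\vp,\Delta\vp_*\big)+2B(\vp,\vp_*)\\
&=2(v,v_*)-\big((v-v_*)\cdot\nabla\chi,\Delta\vp_*\big)-B(\chi,\chi).
\end{align*}
For a.e.\ $t$ we have $\frac12\|\nabla\chi\|^2=E(u)+E(u_*)+(\vp,\Delta\vp_*)$. Using (iii) and the energy identity for $u_*$, we find
\[
\frac12\|\nabla\chi(t)\|^2+\int_0^t\|v-v_*\|^2\le C(u_*)\int_0^t\|\nabla\chi\|^2+\|\nabla\chi\|\,\|v-v_*\| .
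\]
Gronwall's lemma gives $\nabla\chi=0$. Finally $\int_N\chi\,dy=0$, because both maps preserve area, and so $\chi=0$.
\end{proof}

\subsection{Long-time behavior}

When $M$ and $N$ are flat tori, we identify maps with their lifts $\R^2\to\R^2$. A map homotopic to $u_0$ is then the sum of a fixed linear map $L$ and a periodic function. We choose the lifts so that $u_k-u_{k-1}=\tau V_k$.

\begin{proof}[Proof of Theorem \ref{thm:long}]
Since \eqref{dJ} holds for $u$ and $\pd_tu\in L^2(M\times(0,\infty))$, there are times $t_n\in[n,n+1]$ at which (i) holds, $J(u(t_n))$ is bounded and $\|\pd_tu(t_n)\|\to0$. By Lemma \ref{lem:comp}, a subsequence of $u(t_n)$ converges in every $W^{1,r}$, hence uniformly, to some $u_\infty\in\K_\Lambda$. We pass to the limit in \eqref{weak} and recover $p_\infty$ as in \eqref{ELp}.

On round spheres we set $e(f):=E(f)-|M|$. On flat tori we set $e(f):=E(f)-E(L)=\frac12\|\nabla f-L\|^2$. In both cases $e\geq0$, and we claim that
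\[
e(u_k)\le C_1\|V_k\|^2\qquad\text{for all }k\ge1,\text{ with }C_1=C_1(E_0).
\]
On spheres this is contained in \eqref{key2}. On tori it follows from \eqref{key2}, because the Sobolev--Poincar\'e inequality and \eqref{Jhess} give
\[
e(u_k)\le C\|\nabla^2u_k\|_{L^1}^2\le CE_0J(u_k).
\]
By \eqref{den} we get $(1+\frac\tau{2C_1})e(u_k)\le e(u_{k-1})$. Iterating, using \eqref{den} once more and letting $\tau\to0$, we obtain
\[
e(u(t))+\int_t^\infty\|\pd_tu\|^2\,dt'\le Ce^{-4ct}.
\]
Summing over unit time intervals gives $\int_t^\infty\|\pd_tu\|\,dt'\le Ce^{-2ct}$, and hence $\|u(t)-u_\infty\|\le Ce^{-2ct}$.

Moreover $e(u_\infty)=0$. On tori this means that $u_\infty$ is affine. On spheres it means that $\lambda=1$ a.e., so $u_\infty$ and its inverse are $1$-Lipschitz and $u_\infty$ is an isometry. In both cases $u_\infty$ is smooth, and we conclude from the identity
\[
\tfrac12\|\nabla(u-u_\infty)\|^2=e(u)+(\Delta u_\infty,u-u_\infty).\qedhere
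\]
\end{proof}

\subsection{Regularity for large times on flat tori}

Here $M$ and $N$ are flat tori, and constants may also depend on $L$. Given $u\in\A$, we identify functions on $M$ and $N$ through $u$, which preserves all $L^r$ norms. Derivatives of $u$ are taken on $M$, while $Q:=\nabla_N\Delta_N^{-1}\dv_N$ is the projection onto gradient fields on $N$.

A small value of $J(u)$ does not provide a bound on $\nabla u$ in $L^\infty$. The next two lemmas estimate the pressure without such a bound. We use the periodic versions of the following classical facts, where $1<r<\infty$.
\begin{itemize}
\item[(a)] The commutator $[Q,f]$ has norm at most $C_r\|f\|_{BMO}$ on $L^r$ \cite{CRW}.
\item[(b)] There is $\delta_r>0$ such that $e^fQe^{-f}$ has norm at most $C_r$ on $L^r$ whenever $\|f\|_{BMO}\le\delta_r$. Indeed, $|e^f|^r$ is then an $A_r$ weight with uniform constant by the John--Nirenberg inequality, and \cite{CF} applies.
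\item[(c)] For $g\in H^1(M;\R^2)$ we have $|\int_M f\det\nabla g|\le C\|f\|_{BMO}\|\nabla g\|^2$ whenever the integrand is in $L^1$ \cite{CLMS}.
\end{itemize}

\begin{lem}\label{lem:T}
There is $\ve_0>0$ with the following property. If $u\in\A$ and $J(u)\le\ve_0$, then $Q\Delta u=T_u\nabla^2u$, where $T_u$ is a linear operator of norm at most $CJ(u)^{1/2}$ on each of $L^{3/2}$, $L^2$ and $L^{10}$.
\end{lem}

\begin{proof}
Assume first that $u\in\D$. We identify $\R^2$ with $\C$ and set
\[
a=\pd_zu,\qquad b=\pd_{\bar z}u,\qquad c=\tfrac14\Delta u=a_{\bar z}=b_z,\qquad W=|a|^2=\tfrac14w^2,\qquad\zeta=b/\bar a .
\]
The constraint reads $|a|^2-|b|^2=1$, that is, $1-|\zeta|^2=1/W$. Its $\bar z$-derivative is
\[
\bar ac-b\bar c=\bar b\,b_{\bar z}-a\,\overline{a_z}.
\]
Using this relation and its conjugate to compare the coefficients of $dz$ and $d\bar z$, we find
\begin{gather}\label{id1}
\bar a^2\,d\zeta=\bar a\,db-b\,d\bar a=-\overline{a_z}\,du+b_{\bar z}\,d\bar u,\\ \label{id2}
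-2\im(\bar c\,du)=\im(\bar a\,da+\bar b\,db)=\im(da/a)+W\im(\bar\zeta\,d\zeta).
\end{gather}
The last equality follows by substituting $b=\bar a\zeta$.

We read these identities on $N$, where $du=dy_1+i\,dy_2$. Consider the complex vector field $X:=W(\pd_{y_2}\zeta,-\pd_{y_1}\zeta)$. By \eqref{id1} we have $X=\mathcal L\nabla^2u$, where the linear map $\mathcal L$ is $a/\bar a$ times a map with constant coefficients. The form $\im(da/a)$ is closed. Moreover, for a real vector field $Y=Y_1+iY_2$ the form $\im(\bar Y du)=Y_1\,dy_2-Y_2\,dy_1$ is closed exactly when $\dv_NY=0$. Hence the definition of $X$ and \eqref{id2} give
\begin{equation}\label{divs}
\dv_N(X/W)=0,\qquad \dv_N\big(\Delta u+2\im(\bar\zeta X)\big)=0 .
\end{equation}

The bounded quantities $a/w$ and $b/w$ are linear functions of the unit tangent bivector of $\Sigma$, and $\zeta=4ab/w^2$. Therefore $|\nabla_\Sigma\zeta|\le C|A|$, and \eqref{grad} gives $|\nabla_N\zeta|+|\nabla_N\log W|\le C\rho$.

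Now let $u\in\A$ with $J(u)<\infty$, and take a sequence in $\D$ which attains $J(u)$. By Lemma \ref{lem:comp} it converges strongly in every $W^{1,r}$ and weakly in $W^{2,3/2}$. Thus \eqref{divs} holds for $u$, with $X:=\mathcal L\nabla^2u$. By Poincar\'e's inequality we also get
\[
\|\zeta\|_{BMO(N)}+\|\log W\|_{BMO(N)}\le CJ(u)^{1/2}.
\]
From \eqref{divs} we deduce that $Q\Delta u=-2\im Q(\bar\zeta X)=T_u\nabla^2u$, where
\[
T_uY:=-2\im\Big([Q,\bar\zeta]\,\mathcal LY+\bar\zeta\,(Q-WQW^{-1})\,\mathcal LY\Big).
\]
The first term is estimated by (a). For the second we use the conjugation argument of \cite{CRW}. By (b), the holomorphic family $\theta\mapsto W^\theta QW^{-\theta}$ is uniformly bounded on $L^r$ in the disc $|\theta|<\delta_r/\|\log W\|_{BMO}$. This disc contains $\theta=1$ if $\ve_0$ is small, and the Schwarz lemma bounds the norm of $Q-WQW^{-1}$ by $C\|\log W\|_{BMO}$.
\end{proof}

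The next lemma is an inequality of Wente type. As in \cite{CL}, it comes from a $BMO$ bound for a Green function, but here no ellipticity bound is available.

\begin{lem}\label{lem:wente}
Let $u\in\A$ be homotopic to $u_0$, with $\|\nabla^2u\|\le1$, and let $g\in H^1(M;\R^2)$. If $p\in L^1(N)$ has zero mean and $\Delta_Np=\det\nabla_Mg$, then $\|p\|_{L^\infty}\le C\|\nabla_M g\|^2$.
\end{lem}

\begin{proof}
Let $G$ be the Green function of $N$. For a.e.\ $y$ we have
\[
p(y)=\int_MG(u(x)-y)\det\nabla g\,dx,
\]
and the integral converges absolutely. By (c) it suffices to bound the mean oscillation of $G(u(\cdot)-y)$ on discs $B=B_r(x_0)$ with $r\le1$. The diameter of $u(B)$ is bounded, because $\|\nabla u\|_{L^4}\le C$. On $B$ our function is therefore, up to a bounded error, the sum of a bounded number of terms $\frac1{2\pi}\log|u-y'|$ with $y'\in\R^2$.

On the unit disc consider $h(x):=(u(x_0+rx)-y')/r$. This map is injective and area-preserving, and $\|\nabla^2h\|_{L^2}\le C$. Hence $\|h-P\|_{L^\infty}\le C$ for some affine map $P$. Let $R:=1+\|P\|_{L^\infty}$, so that $|h|\le CR$. Since $P$ is affine, $|\{|P|\le t\}|\le C(t+1)/R$ for all $t>0$. Combining this with the preservation of area, we get for $0<\delta<1$
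\[
|\{|h|\le\delta R\}|\le\min\{\pi\delta^2R^2,\ C(\delta+R^{-1})\}\le C\delta^{2/3}.
\]
It follows that $\int_{B_1}\big|\log(|h|/R)\big|\,dx\le C$, which is the required bound.
\end{proof}

We shall also use two formulas for the divergence. If $u\in\A\cap H^2$ and $g\in H^1(M;\R^2)$, then
\begin{equation}\label{piola}
\dv_Ng=\cof\nabla u:\nabla g,\qquad \dv_N\Delta u=-2\sum_{j=1}^2\det\nabla\pd_ju
\end{equation}
in the sense of distributions on $N$. To see this, note that $(\nabla_N\chi)\circ u=\cof\nabla u\,\nabla(\chi\circ u)$ for $\chi\in C^\infty(N)$. The first formula then follows from $\dv\cof\nabla u=0$. The second follows by testing with $\chi\circ u\in W^{1,4}(M)$ the identity
\[
\Delta\det\nabla u=\dv\big((\cof\nabla u)^T\Delta u\big)+2\sum_j\det\nabla\pd_ju,
\]
which holds for all $H^2$ maps by mollification. Finally, if $u,u'\in\A$ and $g=u'-u$, expanding $\det\nabla u'=1$ gives
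\begin{equation}\label{det}
\cof\nabla u:\nabla g=-\det\nabla g .
\end{equation}

\begin{prop}\label{prop:trap}
For every sufficiently small $\ve_1>0$, independently of $\tau$, the following holds. If $k\ge2$ and $\|V_{k-1}\|,\|V_k\|\le\ve_1$, then $\|V_l\|\le\ve_1$ and $\|\nabla^2u_l\|\le2\ve_1$ for all $l\ge k$.
\end{prop}

\begin{proof}
Suppose first that $\|V_l\|\le2\ve_1$ for some $l\ge1$. By \eqref{key2} we have $J(u_l)\le6\ve_1^2$. By \eqref{ELp}, $\Delta u_l-V_l=Q(\Delta u_l-V_l)$. Hence $Y=\nabla^2u_l\in L^{3/2}$ solves
\[
Y=\nabla^2\Delta^{-1}\big(T_{u_l}Y+(I-Q)V_l\big).
\]
For small $\ve_1$ the right-hand side is a $\frac12$-contraction of both $L^{3/2}$ and $L^2$. The two fixed points coincide, so that $u_l\in H^2$ and
\begin{equation}\label{H2}
\|\nabla^2u_l\|\le2\|V_l\| .
\end{equation}

Suppose in addition that $\|V_{l-1}\|\le2\ve_1$, and let $g=u_l-u_{l-1}=\tau V_l$. By \eqref{H2} we have $\|\nabla g\|^2\le\|g\|\|\Delta g\|\le16\tau\ve_1^2$. From \eqref{ELp}, \eqref{piola} and \eqref{det} we obtain
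\[
\Delta_Np_l=-2\sum_j\det\nabla\pd_ju_l-\tau^{-1}\det\nabla g .
\]
Lemma \ref{lem:wente} gives $\|p_l\|_{L^\infty}\le C\ve_1^2\le1$. Now let $u'\in\A$ be homotopic to $u_0$ and set $h=u'-u_l$. Using again \eqref{ELp}, \eqref{piola} and \eqref{det}, we get
\begin{equation}\label{sub}
E(u')-E(u_l)=-(V_l,h)+\int_M\tfrac12|\nabla h|^2-p_l\det\nabla h\,dx\ge-(V_l,h).
\end{equation}
(For this use of a small pressure in the static problem, see \cite{SS}.)

Under the assumptions of the proposition, \eqref{sub} holds for $l=k$. Taking $u'=u_{k+1}$ and using \eqref{den}, we have
\[
\tfrac\tau2\|V_{k+1}\|^2\le E(u_k)-E(u_{k+1})\le\tau(V_k,V_{k+1}),
\]
whence $\|V_{k+1}\|\le2\ve_1$. Thus \eqref{sub} also holds for $l=k+1$. Taking $u'=u_k$ gives $E(u_k)-E(u_{k+1})\ge\tau\|V_{k+1}\|^2$. Therefore $\|V_{k+1}\|\le\|V_k\|$, and we conclude by induction and \eqref{H2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
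By \eqref{den}, at most $2E_0/(\tau\ve_1^2)$ indices satisfy $\|V_k\|>\ve_1$. Hence Proposition \ref{prop:trap} applies for some $k$ with $k\tau\le T_*+2\tau$, where $T_*:=4E_0/\ve_1^2$. Letting $\tau\to0$, we find that
\[
\|\nabla^2u(t)\|\le2\ve_1,\qquad J(u(t))\le\tfrac43\ve_1^2\qquad\text{for all }t>T_* .
\]
Since $\int_0^\infty\|\pd_tu\|\,dt<\infty$, the periodic part $u^\circ:=u-L$ is bounded on $M\times(T_*,\infty)$. As $Q\pd_tu=0$, Lemma \ref{lem:T} turns \eqref{flow} into
\[
\pd_tu^\circ-\Delta u^\circ=-T_{u(t)}\nabla^2u^\circ\qquad\text{for a.e. }t>T_* .
\]

Let $I=(t_0,t_0+2)$ with $t_0\ge T_*$, and let $\chi(t)$ be a smooth cutoff function vanishing near $t_0$. Denote by $Sf$ the spatial Hessian of the solution of the heat equation on $M\times I$ with source $f$ and zero initial datum. The operator $S$ is bounded on $L^r(M\times I)$ for $1<r<\infty$, and $Y=\chi\nabla^2u$ solves
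\[
Y=S(\chi'u^\circ-T_{u(t)}Y).
\]
If $\ve_1$ was chosen small enough, the right-hand side is a contraction of both $L^2$ and $L^{10}$. Hence $\nabla^2u$ and $\pd_tu$ are locally in $L^{10}$ for $t>T_*$. Since $10>4$, the parabolic Sobolev embedding shows that $\nabla u$ is locally bounded, and then so is $\nabla(u^{-1})$.

By \eqref{piola} we have $\Delta_Np=-2\sum_j\det\nabla\pd_ju$. The Calder\'on--Zygmund estimate shows that $f:=(\nabla p)\circ u$ satisfies $\nabla f\in L^5_{loc}$. Differentiating $\pd_tu-\Delta u=-f$ in space and using $5>4$, we see that $\nabla^2u$ is locally bounded.

Suppose that the spatial derivatives of $u$ up to order $m\ge2$ lie in $L^r_{loc}$ for all $r<\infty$. The same is then true for $u^{-1}$. By the equation for $p$, it is true for $f$ up to order $m-1$, and hence for $u$ up to order $m+1$. By induction, all spatial derivatives of $u$ and $\pd_tu$ lie in every $L^r_{loc}$, so $u$ is continuous in time with values in $C^\infty$.

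Next, $f=\cof\nabla u\,\nabla q$, where $q=p\circ u$ is the solution with zero mean of
\[
\dv\big((\cof\nabla u)^T\cof\nabla u\,\nabla q\big)=-2\sum_j\det\nabla\pd_ju .
\]
If $u$ is of class $C^j$ in time with values in $C^\infty$, then so are $q$ and $\pd_tu$. Thus $u$ is smooth for $t>T_*$.

All these bounds are independent of $t_0$, so $u^\circ(t)$ is bounded in each $C^m$ for $t\ge T_*+1$. Interpolation with Theorem \ref{thm:long} completes the proof.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
The Gauss curvatures $K_M$ and $K_N$ have the same mean value $\bar K$ by the Gauss--Bonnet theorem. Let $\psi_M$ and $\psi_N$ solve
\[
\Delta\psi_M=\bar K-K_M,\qquad\Delta\psi_N=\bar K-K_N,
\]
and let $Z:=(\nabla\psi_M,\nabla\psi_N)$, a vector field on $M\times N$. We move the graph of $u$ with velocity $H+Z$. Up to tangential motion this is the flow of \cite{Be}, and in constant curvature it is the mean curvature flow. It has a smooth solution $\Sigma_s$ on a maximal interval $[0,s_*)$, and if $s_*<\infty$ then $|A|$ is unbounded.

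\smallskip\noindent\emph{Step 1: evolution of the Jacobians.}
Let $e_1,e_2$ be an oriented orthonormal frame of $\Sigma_s$, and let $R$ be the ambient curvature endomorphism $R(e_1,e_2)$. For a parallel $2$-form $\Omega$ set $\eta_\Omega:=\Omega(e_1,e_2)$. Summing over $k$, we have
\begin{align*}
\pd_s\eta_\Omega&=\Omega(\nabla_1^\perp H,e_2)+\Omega(e_1,\nabla_2^\perp H)+(\mathrm{Lie}_Z\Omega)(e_1,e_2)-\eta_\Omega\dv_\Sigma Z,\\
\Delta_\Sigma\eta_\Omega&=\Omega(\nabla_k^\perp A_{k1},e_2)+\Omega(e_1,\nabla_k^\perp A_{k2})-|A|^2\eta_\Omega+2\Omega(A_{k1},A_{k2}).
\end{align*}
By the Codazzi equations, the difference of the first two terms in the two lines equals
\[
\sum_i\Omega\big((Re_i)^\perp,e_i\big)=\sum_i\Omega(Re_i,e_i)-2\kappa\,\eta_\Omega,\qquad\kappa:=\langle Re_2,e_1\rangle .
\]
Write $\eta_M,\eta_N$ for the functions corresponding to $\omega_M,\omega_N$, and $j_M,j_N$ for the rotations by a right angle. Then
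\[
R=-(K_M\eta_Mj_M)\oplus(-K_N\eta_Nj_N),\qquad \kappa=K_M\eta_M^2+K_N\eta_N^2,
\]
that is, $R$ acts as $-K_M\eta_Mj_M$ on $TM$ and as $-K_N\eta_Nj_N$ on $TN$. The Gram matrix $P$ of the projections of $e_1,e_2$ to $TM$ satisfies $\det P=\eta_M^2$ and $\det(I-P)=\eta_N^2$. Hence
\[
\sum_i\omega_M(Re_i,e_i)=K_M\eta_M\tr P=K_M\eta_M(1+\eta_M^2-\eta_N^2).
\]
Since $\mathrm{Lie}_Z\omega_M=(\bar K-K_M)\omega_M$, we arrive at
\begin{equation}\label{etaM}
\begin{split}
(\pd_s-\Delta_\Sigma)\eta_M={}&|A|^2\eta_M-2\omega_M(A_{k1},A_{k2})\\
&+\big(\bar K+K_M(\eta_M^2-\eta_N^2)-2\kappa-\dv_\Sigma Z\big)\eta_M .
\end{split}
\end{equation}
The same equation holds with $M$ and $N$ exchanged.

The forms $\omega_M$ and $\omega_N$ are Hodge dual, so on an oriented orthonormal normal frame they take the values $\eta_N$ and $\eta_M$ respectively. Subtracting the two equations, we see that $\eta_M-\eta_N$ solves a linear homogeneous heat equation with smooth coefficients. It vanishes initially, and therefore $\eta_M=\eta_N=:\eta$ for all $s<s_*$.

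Thus $\Sigma_s$ is Lagrangian for the complex structure $\mathsf J=j_M\oplus(-j_N)$, and $h_{ijk}=\langle A_{ij},\mathsf Je_k\rangle$ is fully symmetric. This implies $|H|^2\le\frac43|A|^2$. Since $\mathsf J$ preserves $\omega_M$, it also implies
\[
2\omega_M(A_{k1},A_{k2})=2\eta\sum_k(h_{k11}h_{k22}-h_{k12}^2)=\eta\,(|H|^2-|A|^2).
\]
Equation \eqref{etaM} becomes
\[
(\pd_s-\Delta_\Sigma)\eta=(2|A|^2-|H|^2+\vartheta)\,\eta,\qquad\vartheta:=\bar K-2(K_M+K_N)\eta^2-\dv_\Sigma Z .
\]
As $|\vartheta|\le C$, the maximum principle gives $\eta\ge e^{-Cs}\min_{\Sigma_0}\eta>0$. Both projections of $\Sigma_s$ are then coverings of degree one. Hence $\Sigma_s$ is the graph of some $U_s\in\D$, and $w=1/\eta$ satisfies
\begin{equation}\label{weq}
(\pd_s-\Delta_\Sigma)w=-(2|A|^2-|H|^2+\vartheta)\,w-\frac{2|\nabla_\Sigma w|^2}{w}.
\end{equation}

\smallskip\noindent\emph{Step 2: the estimates.}
We have $\pd_s\,d\mu=(\dv_\Sigma Z-|H|^2)\,d\mu$. By \eqref{w} and \eqref{weq},
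\[
\frac d{ds}E(U_s)=-J_0(U_s)+\frac12\int_Mw^2(\dv_\Sigma Z-\vartheta)\,dx .
\]
The last term is at most $CE(U_s)$. In constant curvature it equals
\[
-\frac K2\int_M(w^2-4)\,dx=-K\big(E(U_s)-|M|\big).
\]
Furthermore, $\pd_sU_s$ is the image of $H+Z$ under the map $(X,Y)\mapsto Y-dU_s\,X$. This map annihilates tangent vectors and sends $\nu_i$ to $\ell_i\beta_i$. Hence $|\pd_sU_s|\le w(|H|+|Z|)$, and \eqref{aux1}, \eqref{aux2} follow.

\smallskip\noindent\emph{Step 3: long-time existence.}
We argue as in \cite{Wa}. Suppose that $s_*<\infty$. By Step 1 the maps $U_s$ are uniformly Lipschitz. In the Euclidean space containing $M\times N$, the normal velocity of $\Sigma_s$ is its mean curvature vector plus a smooth bounded function of the point and the tangent plane. Fix $X_0\in M\times N$ and let
\[
\Gamma(X,s):=\frac1{4\pi(s_*-s)}\exp\Big(-\frac{|X-X_0|^2}{4(s_*-s)}\Big).
\]
White's regularity theorem, in its version with additional forces \cite[Sections 3 and 4]{Wh}, states that the curvature of such a flow stays bounded near $X_0$ if the Gaussian density $\Theta:=\lim_{s\to s_*}\int\Gamma\,d\mu$ is at most $1$. It is therefore enough to show that $\Theta\le1$ for every $X_0$.

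Passing to the normal parametrization adds to \eqref{weq} a term bounded by $C|\nabla_\Sigma w|\le 2|\nabla_\Sigma w|^2/w+Cw$. Huisken's monotonicity formula \cite{Hu}, with a bounded forcing term, then gives
\[
\frac d{ds}\int\Gamma\,d\mu\le C\int\Gamma\,d\mu,\qquad
\frac d{ds}\int w\Gamma\,d\mu\le C\int w\Gamma\,d\mu-\frac23\int w|A|^2\Gamma\,d\mu .
\]
Hence $\Theta$ exists and $\int_0^{s_*}\!\int|A|^2\Gamma\,d\mu\,ds<\infty$. We can thus choose $s_j\to s_*$ such that $(s_*-s_j)\int_{\Sigma_{s_j}}|A|^2\Gamma\,d\mu\to0$.

We dilate $\Sigma_{s_j}$ around $X_0$ by the factor $(s_*-s_j)^{-1/2}$, and use normal coordinates on the two factors. The dilated surfaces are uniformly Lipschitz graphs. By \eqref{hess}, their Hessians tend to zero in $L^2$ on the part of the graph inside any fixed ball. Up to a subsequence, either they leave every compact set, or they converge in $W^{2,2}_{loc}$ to the graph of an affine map. The Lipschitz bound also gives uniform quadratic area growth, so the Gaussian integrals pass to the limit. Thus $\Theta$ is either zero or the Gaussian area of a plane, and $\Theta\le1$.

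By compactness of $M\times N$, the curvature stays bounded as $s\to s_*$. This contradiction shows that $s_*=\infty$.
\end{proof}

\end{document}
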